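\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kak}{\mathrm{Kak}}

\begin{document}

\title{On the Peres--Schlag problem and interior points \\ of projections in Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how large a subset of Euclidean space must be for its typical orthogonal projection to have an interior point, and how many projections can fail to have one.

Let $1\le k<d$, and let $E\subseteq\R^d$ be a Borel set of Hausdorff dimension $s>k+1$. First, the projection of $E$ onto almost every $k$-dimensional subspace has nonempty interior. This replaces the condition $s>2k$ of Falconer--O'Neil and Peres--Schlag by the best possible one, and answers a question of Mattila. Second, the subspaces for which the interior is empty form a set of dimension at most $k(d-k)-(s-k-1)$, and this value is attained for all $d$, $k$, and $s$. We also obtain a slicing theorem that holds for every fiber over an open set, and an application to unions of planes. The upper bounds come from a random projection to $\R^{k+1}$, a truncation of the projected density, and the recently proved Kakeya estimate in $\R^{k+1}$.
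\end{abstract}

\section{Introduction}

Let $G(d,k)$ be the space of $k$-dimensional linear subspaces of $\R^d$. For $V\in G(d,k)$, the \emph{orthogonal projection} $\pi_V$ sends a point of $\R^d$ to the nearest point of $V$. We write $\dim$ for Hausdorff dimension, so that $\dim G(d,k)=k(d-k)$. The phrase ``almost every $V$'' refers to the rotation invariant measure.

There are two simple reasons why all the projections $\pi_V(E)$ of a set $E$ may have empty interior. The first is that $\dim E<k$. The second comes from Besicovitch sets. Let $F\subset\R^{k+1}$ be a Borel null set containing a line in every direction, and regard $E=\R^{k+1}\setminus(F+\Q^{k+1})$ as a subset of $\R^d$. The restriction of $\pi_V$ to $\R^{k+1}$ either is not onto $V$, or has parallel lines as its fibers, and then a dense set of these lines misses $E$. So no $\pi_V(E)$ has an interior point, although $\dim E=k+1$.

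We call $V$ \emph{exceptional} for $E$ if $\pi_V(E)$ has empty interior in $V$, and we let $T_k(E)\subseteq G(d,k)$ be the set of exceptional subspaces. Our first theorem says that no example of larger dimension behaves in this way.

\begin{theorem}\label{th:threshold}
Let $1\le k<d$, and let $E\subseteq\R^d$ be a Borel set with $\dim E>k+1$. Then $\pi_V(E)$ has nonempty interior for almost every $V\in G(d,k)$.
\end{theorem}

By the theorems of Marstrand \cite{Mar} and Mattila \cite{Mat75}, almost every projection has positive measure once $\dim E>k$. Falconer and O'Neil \cite{FO} and Peres and Schlag \cite{PS} found interior points under the assumption $\dim E>2k$. The example above shows that this is optimal for $k=1$. Mattila \cite{Mat19} asked whether it is optimal for larger $k$, the first open case being sets of dimension greater than $3$ in $\R^4$, projected onto planes. Recently, Hong, Liang, and Shen \cite{HLS} treated the finite field version of the problem, and used Kakeya maximal estimates to lower the Euclidean threshold for certain pairs $(d,k)$. Theorem~\ref{th:threshold} gives the exact threshold for every pair.

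Peres and Schlag also proved that $\dim T_k(E)\le k(d-k)-(\dim E-2k)$ when $\dim E>2k$; see also \cite[Chapter 5]{Mat15}. The next two theorems give the sharp form of this estimate.

\begin{theorem}\label{th:exceptional}
Let $1\le k<d$, and let $E\subseteq\R^d$ be a Borel set with $\dim E>k+1$. Then,
\begin{equation}\label{eq:exceptional}
\dim T_k(E)\le k(d-k)-(\dim E-k-1).
\end{equation}
\end{theorem}

\begin{theorem}\label{th:sharp}
Let $1\le k<d$ and $k+1\le s\le d$. There is a compact set $E\subset\R^d$ with $\dim E=s$ and
\[\dim T_k(E)=k(d-k)-(s-k-1).\]
\end{theorem}

The open sets that we find also carry large fibers. The slicing theorem of Marstrand and Mattila \cite[Chapter 10]{Mat95} gives fibers of dimension at least $s-k$ over a set of positive measure. Above the threshold $k+1$, this set can be taken to be open.

\begin{theorem}\label{th:slices}
Let $1\le k<d$ and $s>k+1$, and let $E\subseteq\R^d$ be a Borel set with $\mathcal H^s(E)>0$. For almost every $V\in G(d,k)$, there is a nonempty open set $O\subseteq V$ such that
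\[\dim\big(E\cap\pi_V^{-1}(y)\big)\ge s-k\qquad\text{for every } y\in O.\]
\end{theorem}

The only deep result that we use is the Kakeya estimate in $\R^{k+1}$, stated as Theorem~\ref{th:kakeya} below. For $k=2$, the work of Wang and Zahl \cite{WZ} is enough. For $k\ge3$, we rely on the recent proof of the local smoothing conjecture by OpenAI \cite{OAI}. Section~\ref{sec:discussions} records what our argument gives without these preprints.

\subsection{An application to unions of planes}

Suppose that $F\subseteq\R^d$ contains a translate of every $n$-dimensional subspace, where $n\ge2$. An argument of Bourgain \cite{Bou}, presented in general form by Oberlin \cite{Obe}, deduces from the Kakeya maximal estimate that $F$ has positive measure; see \cite{Li} for related recent work. Over finite fields, more is true. Ellenberg, Oberlin, and Tao \cite{EOT} showed that such a set omits only $O(q^{d-n+1})$ points of $\F_q^d$. Theorem~\ref{th:exceptional} gives a Euclidean counterpart, in which the set of directions may also be restricted.

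\begin{theorem}\label{th:planes}
Let $2\le n<d$, let $\Sigma\subseteq G(d,n)$ be nonempty, and let $F\subseteq\R^d$ be a Borel set containing a translate of each $W\in\Sigma$. Then,
\[\dim\big(\R^d\setminus(F+\Q^d)\big)\le d-n+1+\big(n(d-n)-\dim\Sigma\big).\]
In particular, $F$ has positive measure if $\dim\Sigma>n(d-n)-(n-1)$.
\end{theorem}

\begin{proof}
Put $E=\R^d\setminus(F+\Q^d)$ and $k=d-n$. We may assume that $\dim E>k+1$. If $x+W\subseteq F$, then $\pi_{W^\perp}(E)$ misses the dense set $\pi_{W^\perp}(x+\Q^d)$. Thus $\dim T_k(E)\ge\dim\Sigma$, and the bound follows from \eqref{eq:exceptional}. If $F$ is null, then $\dim E=d$, which gives the last assertion.
\end{proof}

\subsection{Main ideas}

Our starting point is the method that Bright, Lund, and Pham \cite{BLP} used for radial projections in $\F_q^d$. They pass to a random quotient of dimension $k+1$, count colliding pairs to see that the set and its exceptional set both remain large, and finish with a theorem in codimension one. In the same spirit, we factor a projection of rank $k$ as
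\[\R^d\xrightarrow{\ \Pi\ }\R^{k+1}\xrightarrow{\ p\ }\R^k.\]
The fibers of $p$ are lines, and our theorem in codimension one is the Kakeya estimate.

The finite field model explains the exponent in \eqref{eq:exceptional}. If $|E|=q^s$, then a count of collisions shows that $\Pi(E)$ typically omits a proportion $O(q^{-(s-k-1)})$ of $\F_q^{k+1}$. If $p(\Pi(E))$ is not all of $\F_q^k$, then the omitted set contains a line parallel to $\ker p$. By the Kakeya estimate, the proportion of directions in which this can happen is also $O(q^{-(s-k-1)})$.

In $\R^d$, we put a Frostman measure $\mu$ on $E$, and let $F_j$ be its image under $\Pi$, smoothed at scale $2^{-j}$. The count of collisions becomes Lemma~\ref{lem:projection}, which implies that $F_{j+1}-F_j$ is tiny outside a set of measure about $2^{-j(s-k-1)}$. On that set the difference may be very large, and this is what obstructs a proof that the image of $\mu$ in $\R^k$ has a continuous density. However, the image of a set does not depend on multiplicities. We therefore discard them \emph{between} the two projections, and consider
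\[\Phi_j(y)=\int_{p^{-1}(y)}\min\{|F_j|,1\}.\]
Now only the length of the intersection of a line with the bad set matters. By the Kakeya estimate, this length is small for \emph{every} line in a typical direction (Lemma~\ref{lem:lines}). Hence $\Phi_j$ converges uniformly. The limit is a nonzero continuous function that vanishes outside the projection of $E$ (Lemma~\ref{lem:truncation}).

Several ingredients have earlier sources. The kernel estimate in Lemma~\ref{lem:projection} is a form of the one in \cite{PS}. Combining $L^2$ smoothing for one projection with a Kakeya estimate in the quotient goes back to Bourgain \cite{Bou}, and Hong, Liang, and Shen \cite{HLS} brought that method to the present problem. The step that leads to the sharp exponent is the truncation in the intermediate space. For Theorem~\ref{th:sharp}, we combine Besicovitch's duality between points and lines \cite{Bes} with arithmetic Cantor sets of the kind used by Kaufman and Mattila \cite{KM} and Falconer \cite{Fal}.

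\subsection{Discussions}\label{sec:discussions}

The proof accepts any Kakeya estimate in $\R^{k+1}$. Theorem~\ref{th:general} shows that an estimate with a loss of $\delta^{-\kappa}$ gives Theorems~\ref{th:threshold} and~\ref{th:exceptional} with $k+1+\kappa$ in place of $k+1$. C\'ordoba's $L^2$ argument \cite{Cor} allows $\kappa=k-1$, and returns exactly the threshold $2k$. Wolff's theorem \cite{Wol} allows $\kappa=(k-1)/2$, and gives the threshold $(3k+1)/2$. So the results of \cite{FO,PS} are improved for every $k\ge2$ even if one uses only the Kakeya estimates known in 1995.

The condition $\dim E>2k$ is never satisfied when $d\le2k$, and this range includes sums of two sets. Let $E_1,E_2\subseteq\R^k$ be Borel sets with $\dim E_1+\dim E_2>k+1$. Applying Theorem~\ref{th:threshold} to $E_1\times E_2$, we find that $E_1+gE_2$ has nonempty interior for almost every $k\times k$ matrix $g$.

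We make no claim that the projected measures have continuous densities. We also do not treat the nonlinear families of maps in \cite{PS}, which need not factor through $\R^{k+1}$ in the way that we require.

\section{Notation, terminology, and basic facts about Hausdorff dimension}

We write $X\ll Y$ if $X\le CY$, where $C$ depends only on $d$, on the exponents $s$ and $\kappa$, and on any parameters shown as subscripts. Lebesgue measure, and surface measure on a sphere, are denoted by $|\cdot|$. A \emph{cube of generation $j$} in $\R^n$ is a set $2^{-j}(m+[0,1)^n)$ with $m\in\Z^n$. We use three standard facts; see \cite[Chapters 7--9]{Mat95}.

\begin{itemize}
\item[(F1)] (Frostman.) If $E$ is Borel and $\mathcal H^s(E)>0$, then there is a nonzero measure $\mu$ with compact support in $E$ such that
\begin{equation}\label{eq:frostman}
\mu(B(x,r))\le r^s\qquad\text{for all } x \text{ and all } r>0.
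\end{equation}
\item[(F2)] (Marstrand, Mattila.) If $S\subseteq\R^m\times\R^n$ is Borel, then $\{u+Lv:(u,v)\in S\}$ has dimension $\min\{m,\dim S\}$ for almost every $m\times n$ matrix $L$.
\item[(F3)] Let $S\subseteq\R^m\times\R^n$. If the fiber $\{v:(u,v)\in S\}$ is nonempty and has dimension at least $\sigma$ for a set of $u$ of positive outer measure, then $\dim S\ge m+\sigma$.
\end{itemize}

Except in Section~\ref{sec:sharp}, we assume that $\ell:=d-k-1\ge1$, since otherwise Theorems~\ref{th:threshold}, \ref{th:exceptional}, and~\ref{th:slices} are vacuous. For a $(k+1)\times\ell$ matrix $M$ and a vector $a\in\R^k$, define
\begin{align*}
\Pi_M(x',z)&=x'+Mz, & (x',z)&\in\R^{k+1}\times\R^\ell,\\
p_a(y,t)&=y+ta, & (y,t)&\in\R^k\times\R.
\end{align*}
The fiber $p_a^{-1}(y)$ is the line parametrized by
\[\gamma_{a,y}(t)=(y-ta,t).\]
Let $P_{M,a}=p_a\circ\Pi_M$ and $V(M,a)=(\ker P_{M,a})^\perp\in G(d,k)$. The map $P_{M,a}$ is $\pi_{V(M,a)}$ followed by a linear isomorphism from $V(M,a)$ to $\R^k$. So the two maps are interchangeable in questions about interiors and fibers.

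The parameters will range over
\[\Omega=\cM\times\cA,\qquad \cM=[-1,1)^{(k+1)\times\ell},\qquad\cA=[-1,1)^k.\]
The dimension of $\Omega$ is $D=(k+1)\ell+k=k(d-k)+\ell$. Passing from $G(d,k)$ to $\Omega$ does not increase the codimension of an exceptional set.

\begin{lemma}\label{lem:chart}
Let $T\subseteq G(d,k)$ and $0\le\tau\le k(d-k)$. For $g\in O(d)$, put $Z_g=\{(M,a)\in\Omega:V(M,a)\in gT\}$. If $\dim Z_g\le D-\tau$ for all $g$, then $\dim T\le k(d-k)-\tau$. If every $Z_g$ is null, then $T$ is null.
\end{lemma}

\begin{proof}
Let $U$ consist of the first $k$ rows of $M$, and let $u^{\mathsf T}$ be the last row. The matrix of $P_{M,a}$ is $[\,I_k\mid X\,]$, where $X=[\,a\mid U+au^{\mathsf T}\,]$, and $V(M,a)$ is its row space $V_X$. The map $X\mapsto V_X$ is a chart of $G(d,k)$, and $(M,a)\mapsto(X,u)$ is a diffeomorphism of $\R^D$ fixing the origin. Hence there are open balls $\mathcal X\subset\R^{k(d-k)}$ and $\mathcal U\subset\R^\ell$ about the origin such that $Z_g$ contains a diffeomorphic copy of
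\[\{X\in\mathcal X:V_X\in gT\}\times\mathcal U.\]
Finitely many rotations of $\{V_X:X\in\mathcal X\}$ cover $G(d,k)$. The two claims now follow from (F3) and from Fubini's theorem.
\end{proof}

Finally, put $\rho=1/(2d)$. We call $\mu$ an \emph{$s$-measure} if it is nonzero, satisfies \eqref{eq:frostman}, and is supported in $B(0,\rho/d)$. The measure in (F1) becomes an $s$-measure after a restriction and a translation, and rotations preserve $s$-measures. If $x$ is in the support of an $s$-measure and $M\in\cM$, then the last coordinate of $\Pi_Mx$ lies in $[-\rho,\rho]$.

\section{Proof of Theorems~\ref{th:threshold} and~\ref{th:exceptional}}

We begin with the random projection to $\R^{k+1}$. For a function $\eta$ on $\R^{k+1}$, write $\eta_j(w)=2^{j(k+1)}\eta(2^jw)$. Fix a real Schwartz function $\phi$ such that $\widehat\phi=1$ on $B(0,1)$ and $\widehat\phi=0$ outside $B(0,2)$. For a finite, compactly supported measure $\nu$ on $\R^d$, define
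\[F_j^\nu(M,w)=\int\phi_j(w-\Pi_Mx)\,d\nu(x),\qquad\Delta_j^\nu=F_{j+1}^\nu-F_j^\nu.\]
Since $\phi$ decays rapidly,
\begin{equation}\label{eq:offsupport}
\lim_{j\to\infty}F_j^\nu(M,w)=0\qquad\text{whenever } w\notin\Pi_M(\operatorname{spt}\nu).
\end{equation}
For a function $H$ on $\cM\times\R^{k+1}$, let $[H]_j$ be the function whose value on each cube of generation $j$ is the supremum of $|H|$ over that cube.

\begin{lemma}\label{lem:projection}
Let $0<s\le d$, and let $\nu$ be a measure supported in $B(0,1)$ that satisfies \eqref{eq:frostman}. Then, for every $j\ge0$,
\[\int_{\cM}\int_{\R^{k+1}}[\Delta_j^\nu]_j^2\,dw\,dM\ll2^{-j(s-k-1)}\,\nu(\R^d).\]
\end{lemma}

\begin{proof}
Put $\delta=2^{-j}$ and $N=(k+1)(\ell+1)$. If $R\subset\R^N$ is a cube of side $\delta$ and $H$ is smooth, the Sobolev inequality on the unit cube gives, after rescaling,
\[|R|\sup_R|H|^2\ll\sum_{|\beta|\le N}\int_R\big|\delta^{|\beta|}\partial^\beta H\big|^2.\]
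We apply this to $\Delta_j^\nu$ and sum over the cubes. It then suffices to bound the integral of $|\delta^{|\beta|}\partial^\beta\Delta_j^\nu|^2$ for each $|\beta|\le N$, where derivatives are taken in both $M$ and $w$.

Let $\psi=\phi_1-\phi$, so that $\Delta_j^\nu(M,w)=\int\psi_j(w-\Pi_Mx)\,d\nu(x)$. Differentiating under the integral, we get
\[\delta^{|\beta|}\partial^\beta\Delta_j^\nu(M,w)=\int\eta_j(w-\Pi_Mx)\,h(x)\,d\nu(x),\]
where $\eta$ is a derivative of $\psi$, and $h(x',z)$ is a monomial in $z$, up to sign. In particular, $|h|\le1$ on the support of $\nu$, and $\widehat\eta$ is supported in $\{1\le|\xi|\le4\}$.

Fix a smooth, compactly supported function $\chi\ge1_{\cM}$, and define $\theta$ by $\widehat\theta=|\widehat\eta|^2$. Expanding the square,
\begin{equation}\label{eq:collisions}
\iint\chi(M)\big|\delta^{|\beta|}\partial^\beta\Delta_j^\nu\big|^2\,dw\,dM=\iint\Lambda(x_1-x_2)h(x_1)h(x_2)\,d\nu(x_1)\,d\nu(x_2),
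\end{equation}
where $\Lambda(x)=\int\chi(M)\theta_j(\Pi_Mx)\,dM$. We claim that
\begin{equation}\label{eq:kernel}
|\Lambda(x)|\ll\delta^{-k-1}(1+|x|/\delta)^{-d-1}.
\end{equation}
Write $x=(x',z)$, and let $C_0=1+2\sup\{\|M\|:\chi(M)\ne0\}$. If $|x'|>C_0|z|$, then $|\Pi_Mx|\ge|x'|/2\ge|x|/4$ on the support of $\chi$, and \eqref{eq:kernel} follows from the decay of $\theta$. If $|x'|\le C_0|z|$, we use Fourier inversion to write
\[\Lambda(x)=\int|\widehat\eta(\delta\xi)|^2e^{2\pi i\xi\cdot x'}\,\widehat\chi(-\xi z^{\mathsf T})\,d\xi.\]
The integrand vanishes unless $\delta^{-1}\le|\xi|\le4\delta^{-1}$. For such $\xi$, the matrix $\xi z^{\mathsf T}$ has norm $|\xi||z|\gg|x|/\delta$, and \eqref{eq:kernel} follows from the decay of $\widehat\chi$.

By \eqref{eq:frostman} and \eqref{eq:kernel}, for every $x_1$,
\[\int|\Lambda(x_1-x_2)|\,d\nu(x_2)\ll\delta^{-k-1}\sum_{i\ge0}2^{-i(d+1)}(2^i\delta)^s\ll\delta^{s-k-1}.\]
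Inserting this in \eqref{eq:collisions} completes the proof.
\end{proof}

Next we state the estimate in codimension one. For $f:\R^n\to\R$, $e\in S^{n-1}$, and $0<\delta\le1$, let $f_\delta^*(e)$ be the supremum of the averages of $|f|$ over cylinders of length $1$ and radius $\delta$ with axis parallel to $e$.

\begin{theorem}[Kakeya maximal estimate \cite{Cor,OAI3,OAI}]\label{th:kakeya}
For every $n\ge2$ and $\eps>0$,
\[\|f_\delta^*\|_{L^n(S^{n-1})}\le C_{n,\eps}\,\delta^{-\eps}\|f\|_{L^n(\R^n)}.\]
\end{theorem}

The cases $n=2$ and $n=3$ are in \cite{Cor} and \cite{OAI3}. The general case follows from the local smoothing theorem \cite{OAI} (see \cite{XW} for an exposition) through the known implications from local smoothing to Bochner--Riesz \cite{Sog}, from Bochner--Riesz to restriction \cite{Tao}, and from restriction to the Kakeya maximal estimate \cite{Bou}.

We need only a weak form of Theorem~\ref{th:kakeya}. For $\kappa\ge0$, let $\Kak(n,\kappa)$ be the following statement: for every $\eps>0$ there are $m,C>0$ such that
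\begin{equation}\label{eq:weakKakeya}
\big|\{e\in S^{n-1}:(1_S)^*_\delta(e)>\lambda\}\big|\le C\delta^{-\kappa-\eps}\lambda^{-m}|S|
\end{equation}
for all Borel sets $S\subseteq\R^n$ and all $0<\delta,\lambda\le1$. By Chebyshev's inequality, Theorem~\ref{th:kakeya} implies $\Kak(n,0)$. The statement $\Kak(3,0)$ also follows from \cite[Theorem 1.2]{WZ}. Wolff's $L^{(n+2)/2}$ estimate \cite{Wol} implies $\Kak(n,(n-2)/2)$.

\begin{lemma}\label{lem:lines}
Assume $\Kak(k+1,\kappa)$. Let $j\ge1$, and let $S\subseteq\cM\times\R^{k+1}$ be a union of cubes of generation $j$. Then there is a union $Z(S)\subseteq\Omega$ of cubes of generation $j$ such that
\[|Z(S)|\ll_\eps2^{j(\kappa+\eps)}|S|\qquad\text{for every }\eps>0,\]
and such that, for all $(M,a)\in\Omega\setminus Z(S)$ and all $y\in\R^k$,
\begin{equation}\label{eq:lines}
\big|\{t\in[-\rho,\rho]:(M,\gamma_{a,y}(t))\in S\}\big|\le j^{-2}.
\end{equation}
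\end{lemma}

\begin{proof}
Put $\delta=2^{-j}$. Let $Z(S)$ be the union of those cubes $I\times J\subseteq\cM\times\cA$ of generation $j$ that contain a pair $(M,a)$ for which \eqref{eq:lines} fails for some $y$.

Fix $I$. The set $S_I=\{w:(M,w)\in S\}$ is the same for all $M\in I$, and it is a union of cubes of side $\delta$. Its $3\delta$-neighborhood $S_I'$ therefore satisfies $|S_I'|\ll|S_I|$.

Suppose that \eqref{eq:lines} fails for $(M,a)\in I\times J$ and $y$, and let $b$ be any point of $J$. For $|t|\le\rho$ we have $|\gamma_{b,y}(t)-\gamma_{a,y}(t)|\le\delta$. The segment $\gamma_{b,y}([-\rho,\rho])$ has length at most $1$, so it lies on the axis of a cylinder of length $1$ and radius $\delta$. Whenever $\gamma_{a,y}(t)\in S_I$, the cross section of this cylinder through $\gamma_{b,y}(t)$ is contained in $S_I'$. Since $\gamma_{b,y}$ has speed at least $1$, it follows that
\[(1_{S_I'})^*_\delta(e(b))>j^{-2},\qquad\text{where } e(b)=\frac{(-b,1)}{|(-b,1)|}.\]
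The map $b\mapsto e(b)$ is bi-Lipschitz on $\cA$. Using \eqref{eq:weakKakeya} with $\eps/2$ in place of $\eps$, we obtain
\[\sum_{J:\,I\times J\subseteq Z(S)}|J|\ll_\eps\delta^{-\kappa-\eps/2}j^{2m}|S_I|\ll_\eps\delta^{-\kappa-\eps}|S_I|.\]
Now multiply by $|I|$ and sum over $I$.
\end{proof}

We combine the two lemmas by truncating. For an $s$-measure $\mu$ and $(M,a)\in\Omega$, define continuous functions on $\R^k$ by
\begin{equation}\label{eq:Phi}
\Phi_j^{M,a}(y)=\int_{-\rho}^{\rho}\min\big\{|F_j^\mu(M,\gamma_{a,y}(t))|,1\big\}\,dt.
\end{equation}

\begin{lemma}\label{lem:truncation}
Assume $\Kak(k+1,\kappa)$. Let $\mu$ be an $s$-measure with support $K$, where $k+1+\kappa<s\le d$, and put $\tau=s-k-1-\kappa$. There is a set $Z\subset\Omega$ with $\dim Z\le D-\tau$ such that the following holds for every $(M,a)\in\Omega\setminus Z$. The functions $\Phi_j^{M,a}$ converge uniformly to a function $\Phi^{M,a}$, and
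\[O_{M,a}=\{y\in\R^k:\Phi^{M,a}(y)>0\}\]
is a nonempty open set contained in $P_{M,a}(K)$.
\end{lemma}

\begin{proof}
Write $F_j=F_j^\mu$ and $\Delta_j=\Delta_j^\mu$. For $j\ge1$, let
\begin{align*}
S_j&=\big\{(M,w)\in\cM\times\R^{k+1}:[\Delta_j]_j(M,w)>j^{-2}\big\},\\
\cM_j&=\Big\{M\in\cM:\int[\Delta_j]_j(M,w)^2\,dw>j^{-4}\Big\}.
\end{align*}
Both sets are unions of cubes of generation $j$. By Lemma~\ref{lem:projection} and Markov's inequality, both have measure $\ll j^42^{-j(s-k-1)}$. Put $Z_j=Z(S_j)\cup(\cM_j\times\cA)$, and let $Z$ be the set of points that lie in infinitely many $Z_j$. Lemma~\ref{lem:lines} gives $|Z_j|\ll_\eps2^{-j(\tau-\eps)}$, so $Z_j$ consists of $\ll_\eps2^{j(D-\tau+\eps)}$ cubes of side $2^{-j}$. Covering $Z$ by $\bigcup_{j\ge j_0}Z_j$ and letting $j_0\to\infty$, we find that $\mathcal H^{D-\tau+2\eps}(Z)=0$. Hence $\dim Z\le D-\tau$.

Fix $(M,a)\in\Omega\setminus Z$, and drop the superscripts. For real $u$ and $v$,
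\[\big|\min\{|u|,1\}-\min\{|v|,1\}\big|\le\min\{|u-v|,1\}.\]
For all large $j$ we have $(M,a)\notin Z(S_j)$, and so \eqref{eq:lines} gives, for every $y$,
\[|\Phi_{j+1}(y)-\Phi_j(y)|\le\int_{-\rho}^\rho\Big(j^{-2}+1_{S_j}(M,\gamma_{a,y}(t))\Big)\,dt\le2j^{-2}.\]
Thus $\Phi_j$ converges uniformly to a continuous function $\Phi\ge0$, and $O_{M,a}$ is open.

If $y\notin P_{M,a}(K)$, then the line $\gamma_{a,y}$ misses $\Pi_M(K)$. By \eqref{eq:offsupport} and dominated convergence, $\Phi(y)=0$. Therefore $O_{M,a}\subseteq P_{M,a}(K)$.

It remains to see that $\Phi$ is not identically zero. For all large $j$ we have $M\notin\cM_j$, so that $\|\Delta_j(M,\cdot)\|_2\le j^{-2}$. Hence $F_j(M,\cdot)$ converges to a function $f$, both in $L^2$ and almost everywhere. Since $\int\phi=1$, it also converges in the sense of distributions to the image of $\mu$ under $\Pi_M$. So $f$ is the density of this image, which is a nonzero positive measure supported in $\R^k\times[-\rho,\rho]$. The map $(y,t)\mapsto\gamma_{a,y}(t)$ preserves Lebesgue measure. By Fubini's theorem and dominated convergence,
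\[\Phi(y)=\int_{-\rho}^\rho\min\{f(\gamma_{a,y}(t)),1\}\,dt\]
for almost every $y$. It follows that $\int\Phi=\int\min\{f,1\}>0$.
\end{proof}

This gives the following general form of the exceptional set estimate.

\begin{theorem}\label{th:general}
Assume $\Kak(k+1,\kappa)$, and let $E\subseteq\R^d$ be a Borel set with $\dim E>k+1+\kappa$. Then,
\[\dim T_k(E)\le k(d-k)-(\dim E-k-1-\kappa).\]
\end{theorem}

\begin{proof}
Let $k+1+\kappa<s<\dim E$, and put $\tau=s-k-1-\kappa$. Translating $E$ does not change $T_k(E)$, so by (F1) we may assume that $E$ contains the support of an $s$-measure. The same is then true of $gE$ for every $g\in O(d)$, and $T_k(gE)=gT_k(E)$. By Lemma~\ref{lem:truncation},
\[\dim\{(M,a)\in\Omega:V(M,a)\in gT_k(E)\}\le D-\tau.\]
Lemma~\ref{lem:chart} yields $\dim T_k(E)\le k(d-k)-\tau$. Now let $s$ increase to $\dim E$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:threshold} and~\ref{th:exceptional}]
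By Theorem~\ref{th:kakeya}, we may take $\kappa=0$ in Theorem~\ref{th:general}, and this is Theorem~\ref{th:exceptional}. In particular, $\dim T_k(E)<k(d-k)$, so $T_k(E)$ is null.
\end{proof}

\section{Proof of Theorem~\ref{th:sharp}}\label{sec:sharp}

We construct a set of dimension $s$ that misses a dense family of parallel hyperplanes for many normal vectors. Every subspace that contains one of these vectors is exceptional.

Let $m_j=j!$. For $0\le\beta\le1$, define
\[N_\beta=\{1,2,\ldots\}\setminus\bigcup_{j\ge1}(\beta m_j,\,m_j+j],\qquad C_\beta=\Big\{\sum_{i\in N_\beta}c_i2^{-i}:c_i\in\{0,1\}\Big\}.\]
Let $\lambda_\beta$ be the probability measure on the compact set $C_\beta$ obtained by choosing the digits $c_i$ independently and uniformly. The set $N_0$ is empty. For $\beta>0$, the lower density of $N_\beta$ is attained along the right endpoints $m_j+j$ of the removed intervals, and it equals $\beta$ because $(m_{j-1}+j)/m_j\to0$. Consequently,
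\begin{equation}\label{eq:mass}
\lambda_\beta(B(x,r))\ll_{\beta,\eps}r^{\beta-\eps}\qquad\text{for } 0<r\le1\text{ and }\eps>0.
\end{equation}
Moreover, for every $j$,
\begin{equation}\label{eq:lattice}
C_\beta\subseteq\big(2^{-\lfloor\beta m_j\rfloor}\Z\cap[0,1]\big)+[0,2^{-m_j-j}].
\end{equation}

\begin{lemma}\label{lem:hyperplanes}
Let $2\le s\le d$. There are compact sets $E\subset\R^d$ and $\Theta\subset\R^{d-1}$, with $\dim E=s$ and $\dim\Theta\ge d+1-s$, such that $\{(1,\theta)\cdot x:x\in E\}$ has empty interior for every $\theta\in\Theta$.
\end{lemma}

\begin{proof}
Put $\alpha=(d-s)/(d-1)$, and let
\[X=C_\alpha^{\,d-1}\times C_1\subset\R^{d-1}\times\R,\qquad Y=C_{1-\alpha}^{\,d-1}\subset\R^{d-1}.\]
By \eqref{eq:mass} and the mass distribution principle, $\dim X\ge(d-1)\alpha+1=d+1-s$. Consider the compact set
\[A=\{\xi\cdot z+b:(\xi,b)\in X,\ z\in Y\}\subseteq[0,d].\]
Since $\lfloor\alpha m_j\rfloor+\lfloor(1-\alpha)m_j\rfloor\le m_j$, \eqref{eq:lattice} shows that every point of $A$ is within $2d\cdot2^{-m_j-j}$ of $2^{-m_j}\Z$. Thus $|A|\ll2^{-j}$ for every $j$, and $A$ is null.

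Since $d+1-s\le d-1$, (F2) provides $v\in\R^{d-1}$ with $|v|\le1/(2d)$ such that
\[\Theta=\{\xi+bv:(\xi,b)\in X\}\]
has dimension at least $d+1-s$. The projective map $h(z)=z/(1-v\cdot z)$ is bi-Lipschitz on $[0,1]^{d-1}$, and
\begin{equation}\label{eq:duality}
(\xi+bv)\cdot h(z)+b=\frac{\xi\cdot z+b}{1-v\cdot z}.
\end{equation}
Define
\[E_0=\big\{(u,h(z)):u\in[0,1],\ z\in Y,\ u\notin\Q-(1-v\cdot z)^{-1}A\big\}.\]
This is a Borel set, since its complement in $[0,1]\times h(Y)$ is a countable union of compact sets. Let $\nu$ be the product of Lebesgue measure on $[0,1]$ with the image of $\lambda_{1-\alpha}^{d-1}$ under $h$. As $A$ is null, Fubini's theorem gives $\nu(E_0)=1$. Choose a compact set $E\subseteq E_0$ with $\nu(E)>0$.

We have $1+(d-1)(1-\alpha)=s$. So \eqref{eq:mass} gives $\nu(B(x,r))\ll_\eps r^{s-\eps}$ for $r\le1$, and $\dim E\ge s$. By \eqref{eq:lattice}, the set $[0,1]\times Y$ is covered by $\ll2^{sm_j}$ cubes of side $2^{-m_j}$, and so $\dim E\le s$.

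Finally, let $\theta=\xi+bv$ with $(\xi,b)\in X$. For $x=(u,h(z))\in E$, \eqref{eq:duality} shows that
\[(1,\theta)\cdot x+b=u+\frac{\xi\cdot z+b}{1-v\cdot z}\notin\Q.\]
Hence $\{(1,\theta)\cdot x:x\in E\}$ misses the dense set $\Q-b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Take $E$ and $\Theta$ from Lemma~\ref{lem:hyperplanes}. Suppose that $V\in G(d,k)$ contains $(1,\theta)$ for some $\theta\in\Theta$. Then $(1,\theta)\cdot x=(1,\theta)\cdot\pi_V(x)$ for all $x$. A nonzero linear functional on $V$ is an open map, so $V\in T_k(E)$.

To count these subspaces, we use the chart
\[V_{L,c}=\{(u,u',uc+Lu'):u\in\R,\ u'\in\R^{k-1}\},\qquad L\in\R^{(d-k)\times(k-1)},\quad c\in\R^{d-k}.\]
Write $\theta=(\theta',\theta'')\in\R^{k-1}\times\R^{d-k}$. Then $V_{L,c}$ contains $(1,\theta)$ exactly when $c=\theta''-L\theta'$. Since $s\ge k+1$, we have $d+1-s\le d-k$. By (F2), for almost every $L$, the set $\{\theta''-L\theta':\theta\in\Theta\}$ has dimension at least $d+1-s$. (If $k=1$, there is no $L$, and this set is $\Theta$ itself.) By (F3),
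\[\dim T_k(E)\ge(k-1)(d-k)+d+1-s=k(d-k)-(s-k-1).\]
The reverse inequality is Theorem~\ref{th:exceptional} when $s>k+1$, and is trivial when $s=k+1$.
\end{proof}

\section{Proof of Theorem~\ref{th:slices}}

Here we apply Lemmas~\ref{lem:projection} and~\ref{lem:lines} to all the dyadic pieces of a measure at once. Let $\mu$ be an $s$-measure with support $K$, where $k+1<s\le d$. For $i\ge0$, let $\cD_i$ be the finite set of cubes of generation $i$ in $\R^d$ that meet $K$. For such a cube $R$, write $F_j^R$ and $\Delta_j^R$ for the functions associated with the restriction of $\mu$ to $R$. For $j\ge1$, define
\[G_j=\sum_{R\in\cD_j}[F_j^R]_j^2+\sum_{i=0}^j\sum_{R\in\cD_i}[\Delta_j^R]_j^2.\]
The decay of $\phi$ gives
\[[F_j^R]_j(M,w)\ll2^{j(k+1)}\int_R(1+2^j|w-\Pi_Mx|)^{-d}\,d\mu(x).\]
By Minkowski's inequality, $\int[F_j^R]_j^2\,dw\ll2^{j(k+1)}\mu(R)^2$, and this is $\ll2^{-j(s-k-1)}\mu(R)$ when $R\in\cD_j$. Applying Lemma~\ref{lem:projection} to the remaining terms, we obtain
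\begin{equation}\label{eq:G}
\int_{\cM}\int_{\R^{k+1}}G_j\,dw\,dM\ll j\,2^{-j(s-k-1)}.
\end{equation}
The next lemma shows that decay of $G_j$ at a point forces the fiber of $\Pi_M$ over that point to be large.

\begin{lemma}\label{lem:fiber}
Let $\sigma>0$, and suppose that $G_j(M,w)\le2^{-j\sigma}$ for all $j\ge j_0$. Then $f=\lim_jF_j^\mu(M,w)$ exists. If $f\ne0$, then $\dim(K\cap\Pi_M^{-1}(w))\ge\sigma$.
\end{lemma}

\begin{proof}
For $R\in\cD_i$ and $j\ge\max\{i,j_0\}$, we have $|\Delta_j^R(M,w)|\le2^{-j\sigma/2}$. So each limit $f_R=\lim_jF_j^R(M,w)$ exists, and so does $f=\sum_{R\in\cD_0}f_R$. Writing $f_R=F_i^R(M,w)+\sum_{j\ge i}\Delta_j^R(M,w)$ and using the triangle inequality in $\ell^2(\cD_i)$, we get
\begin{equation}\label{eq:energy}
\Big(\sum_{R\in\cD_i}f_R^2\Big)^{1/2}\ll_\sigma2^{-i\sigma/2}\qquad\text{for } i\ge j_0.
\end{equation}

Suppose that the compact set $K_w=K\cap\Pi_M^{-1}(w)$ has dimension less than $\sigma$. Choose $0<\sigma'<\sigma$ with $\mathcal H^{\sigma'}(K_w)=0$, and let $i_0\ge j_0$. Cover $K_w$ by finitely many open balls whose radii $r_n\le2^{-i_0}$ satisfy $\sum_nr_n^{\sigma'}\le1$. Cover the $n$th ball by $O(1)$ dyadic cubes with side in $(r_n/2,r_n]$, and keep the maximal cubes among those that meet $K$. We obtain a finite disjoint family $\mathcal R\subseteq\bigcup_{i\ge i_0}\cD_i$, which has $\ll2^{i\sigma'}$ members of generation $i$.

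The restriction of $\mu$ to the complement of $\bigcup\mathcal R$ is supported in the part of $K$ outside the open balls. The image of that compact set under $\Pi_M$ does not contain $w$. By \eqref{eq:offsupport}, $f=\sum_{R\in\mathcal R}f_R$. The Cauchy--Schwarz inequality and \eqref{eq:energy} now give
\[|f|\ll_\sigma\sum_{i\ge i_0}2^{i(\sigma'-\sigma)/2}.\]
Letting $i_0\to\infty$, we conclude that $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:slices}]
By (F1) and Lemma~\ref{lem:chart}, it is enough to prove the following for every $s$-measure $\mu$ with support $K$: for almost every $(M,a)\in\Omega$, there is a nonempty open set of $y\in\R^k$ for which $\dim(K\cap P_{M,a}^{-1}(y))\ge s-k$. We will use the set $O_{M,a}$ from Lemma~\ref{lem:truncation}, with $\kappa=0$. It is defined, open, and nonempty for almost every $(M,a)$.

Fix $0<\sigma<s-k-1$, and let $S_j'=\{(M,w):G_j(M,w)>2^{-j\sigma}\}$. This is a union of cubes of generation $j$. By \eqref{eq:G} and Lemma~\ref{lem:lines},
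\[|Z(S_j')|\ll_\eps j\,2^{-j(s-k-1-\sigma-\eps)},\]
which is summable if $\eps$ is small. By the Borel--Cantelli lemma, almost every $(M,a)$ lies in only finitely many of the sets $Z(S_j')$.

Fix such a pair, and let $y$ be any point of $O_{M,a}$. By \eqref{eq:lines} and the Borel--Cantelli lemma on $[-\rho,\rho]$, the point $w=\gamma_{a,y}(t)$ satisfies the hypothesis of Lemma~\ref{lem:fiber} for almost every $t$, with $j_0$ depending on $t$. Let $f(t)$ be the corresponding limit. Dominated convergence in \eqref{eq:Phi} gives
\[\int_{-\rho}^\rho\min\{|f(t)|,1\}\,dt=\Phi^{M,a}(y)>0.\]
So $f(t)\ne0$ on a set of positive measure, and for these $t$ we have $\dim\big(K\cap\Pi_M^{-1}(\gamma_{a,y}(t))\big)\ge\sigma$. The sets $\Pi_M^{-1}(\gamma_{a,y}(t))$ are parallel hyperplanes in the affine space $P_{M,a}^{-1}(y)$. Hence (F3) gives
\[\dim\big(K\cap P_{M,a}^{-1}(y)\big)\ge1+\sigma.\]
The set $O_{M,a}$ does not depend on $\sigma$. Letting $\sigma$ increase to $s-k-1$ along a sequence finishes the proof.
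\end{proof}

\end{document}
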